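\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\fa}{\mathfrak a}\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathcal R}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\ep}{\varepsilon}\newcommand{\oo}{\mathbf o}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
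\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

\title{Arithmetic Semicharacteristics and the\\ Parity Conjecture at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the parity conjecture for Bloch--Kato Selmer groups at every odd prime $p$: if $V$ is a geometric symplectic self-dual $p$-adic representation of the Galois group of a number field $K$, then
\[
(-1)^{\dim H^0(K,V)+\dim H^1_f(K,V)}=w(V),
\]
where $w(V)$ is the product of the local root numbers. No assumption is made on automorphy, on the residual representation, or on the type of $V$ at $p$. The left side is the semicharacteristic of a Poincar\'e complex of dimension three. We show that the ratio of the two sides is a character of the Witt group of mod-$p$ Galois representations, that this group is generated by representations induced from automorphic ones, and that the character is trivial on these generators. Applications include the $p$-parity conjecture for all abelian varieties over number fields, for odd $p$.
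\end{abstract}

\tableofcontents

\section{Introduction}
A duality of odd dimension forces the Euler characteristic to vanish and leaves a finer invariant, the parity of half of the cohomology. This \emph{semicharacteristic} occurs in several settings:
\begin{enumerate}
\item for closed oriented manifolds of dimension $4d+1$, where Lusztig, Milnor and Peterson \cite{LMP} computed its dependence on the coefficients;
\item for varieties of even dimension over finite fields, where Carmeli, Shusterman and Zehavi \cite{CSZ} proved the analogous formula in their study of arithmetic Wu classes;
\item for symplectic local systems on curves over finite fields, where it is the sign of the functional equation, and hence a product of local signs;
\item for symplectic Galois representations of number fields, where it is the parity of a Selmer rank.
\end{enumerate}
In the last setting the expected formula is the \emph{parity conjecture}, the reduction modulo $2$ of the Bloch--Kato conjecture. The aim of this paper is to prove it for odd primes.

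Let $K$ be a number field and $E/\Q_p$ a finite extension. A representation $V$ of $G_K$ over $E$ is \emph{geometric} if it is unramified almost everywhere and de Rham above $p$. It is \emph{symplectic} if it has a perfect equivariant alternating pairing $V\times V\to E(1)$. The Selmer complex of such a $V$ is self-dual of dimension three, and its semicharacteristic is
\[
\chi_{1/2}(V):=\dim H^0(K,V)+\dim H^1_f(K,V)\pmod 2.
\]
The Weil--Deligne representations and Hodge--Tate weights of $V$ determine a root number $w(V)=\pm1$; see \S\ref{ss:signs}.

\begin{theorem}[Parity theorem]\label{thm:main}
Let $p$ be odd. For every number field $K$ and every geometric symplectic $p$-adic representation $V$ of $G_K$,
\[
(-1)^{\chi_{1/2}(V)}=w(V).
\]
\end{theorem}

This is \cite[Conjecture~1.7]{BKNO} for odd $p$; see also \cite{Ne07}. It was known for elliptic curves over $\Q$ \cite{DD}, for Hilbert modular forms of parallel weight two \cite{Ne18}, and for many Hilbert modular forms of higher weight \cite{JN,BKNO}. In higher rank, the general results compare two representations that are congruent or lie in a family, under hypotheses at $p$ \cite{Ne07,PX,Ne15,Ne18}. See \cite{GJS} for recent work and further history.

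\begin{example}[See also \S\ref{s:end}]
For an abelian variety $A/K$ and odd $p$, the corank of $\Sel_{p^\infty}(A/K)$ is even if and only if $w(A/K)=1$.
\end{example}

\begin{remark}
For abelian varieties, finiteness of Tate--Shafarevich groups and a rank formula have recently been announced by OpenAI, and a proof of the functional equation has been proposed; see the account in \cite{Geh}. Together these would give another proof of the example. We do not use them, and they do not address general $V$.
\end{remark}

Two intermediate results are of independent interest. The first answers a question of Mazur and Rubin \cite{MR}. For a symplectic de Rham representation $V$ of $G_{\Q_p}$, put
\[
\widehat w_p(V):=w_p(V)\cdot(-1)^{\sum_{h\ge1}(h-1)},
\]
where $h$ runs over the Hodge--Tate weights with multiplicity. For a self-dual lattice $T\subset V$, let $\cF_T\subset H^1(\Q_p,\overline T)$ be the image of $H^1_f(\Q_p,T)$.

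\begin{theorem}[Compatibility of local constants]\label{thm:local}
Let $p$ be odd. Let $T\subset V$ and $T'\subset V'$ be self-dual lattices in symplectic de Rham representations of $G_{\Q_p}$, with an equivariant isometry $\overline T\simeq\overline T{}'$. Then
\[
(-1)^{\dim\cF_T/(\cF_T\cap\cF_{T'})}=\widehat w_p(V)\,\widehat w_p(V').
\]
\end{theorem}

The case of rank two is due to Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, who found the correct form of the statement. The tame abelian potentially Barsotti--Tate case is due to Nekov\'a\v r \cite{Ne18}.

The second result concerns the Witt group $W(\Q)$ of symplectic mod-$p$ representations of $G_\Q$ (\S\ref{ss:signs}).

\begin{definition}\label{def:good}
Let $F$ be totally real. A symplectic representation $\rho\colon G_F\to\GSp_{2n}(E)$ is \emph{good} if:
\begin{enumerate}
\item[(a)] it is attached to a regular algebraic self-dual cuspidal representation $\pi$ of $\GL_{2n}(\mathbf A_F)$;
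\item[(b)] its image is Zariski dense, $n\ge7$, and $n\equiv3\pmod4$;
\item[(c)] its Hodge--Tate weights at every embedding are $\frac12\pm\lambda_i$, with $\lambda_1\ge20$ and $\lambda_{i+1}-\lambda_i\ge20$;
\item[(d)] no power of the cyclotomic character is a constituent of $\overline\rho$.
\end{enumerate}
\end{definition}

\begin{theorem}[Automorphic generation]\label{thm:gen}
For odd $p$, the group $W(\Q)$ is generated by the classes of $\Ind_F^\Q\rho$, with $F$ totally real and $\rho$ good.
\end{theorem}

\begin{remark}
The case $p=2$ is not treated. Oddness is used to recover signs from their reductions, and to know that cyclic base change of degree $p$ loses no information in the Witt group.
\end{remark}

\subsection{Proof strategies}
Put $\delta(V):=(-1)^{\chi_{1/2}(V)}w(V)$. Theorem~\ref{thm:local} implies that $\delta(V)$ depends only on the Witt class of $V$. By Theorem~\ref{thm:gen}, it then remains to treat good representations.

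\subsubsection{The local constants}
If $V$ and $V'$ have Witt equivalent Weil representations, the $(\varphi,\Gamma)$-module of $V\oplus V'$ has a Lagrangian submodule. We compare it with the residual diagonal near the boundary of weight space, where Iwasawa cohomology has an explicit basis. The use of $D^{\psi=0}$ for this purpose follows Colmez and Nakamura \cite{Co,Na,BKNO}. The general case is reduced to this one by Nekov\'a\v r's parity theorem for CM forms.

\subsubsection{Automorphic generation}
We lift modulo $p^N$ after cyclic base changes of degree $p$. We then lift to characteristic zero by Ramakrishna's method \cite{Ra}, in the relative form of \cite{FKP}. The lift is congruent modulo $p^N$ to a fiber of the Dwork family. We prove an automorphy lifting theorem in which such a congruence replaces the usual adequacy hypothesis, with $N$ independent of the base field. It is applied twice, the second time with Harris's tensor product trick as in \cite{BLGGT}. Related uses of $p$-adic approximation and of repeated patching appear in \cite{Th16,NT,DT}.

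\subsubsection{Good representations}
Suppose $\delta(\rho)=-1$. We find a Hilbert modular form $f$, Eisenstein modulo $p$, such that $\rho\otimes\Ad f$ has root number $-1$ and trivial Selmer group. The sign produces a nontempered form on a definite orthogonal group. Vanishing of Selmer groups forces the nearby forms to be endoscopic, and the same sign forbids them to be tempered. This leaves too few congruences at a Taylor--Wiles prime. Producing Selmer classes from Arthur's sign is an idea of Bella\"iche--Chenevier and Skinner--Urban \cite{BC,SU}. Here the level varies and the weight stays fixed, so no finite slope hypothesis is needed.

\subsection{Organization of the paper}
Chapter~\ref{s:bg} fixes conventions on signs, Selmer groups and patching. Chapter~\ref{s:local} proves Theorem~\ref{thm:local}, and Chapter~\ref{s:aut} proves Theorem~\ref{thm:gen}. Chapter~\ref{s:good} treats good representations. Chapter~\ref{s:end} deduces Theorem~\ref{thm:main} and gives specializations.

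\section{Background}\label{s:bg}
From now on $p$ is odd. We write $\OO,\m,k$ for the ring of integers, maximal ideal and residue field of $E$, which is enlarged when necessary. The cyclotomic character $\ep$ has Hodge--Tate weight $1$, reduction $\omega$, and pro-$p$ part $\langle\ep\rangle$. Representations into $\GSp_{2n}$ have multiplier $\ep$. We fix an isomorphism $\overline\Q_p\simeq\mathbf C$.

\subsection{Root numbers and the Witt group}\label{ss:signs}
For a geometric symplectic representation $V$ of $G_\Q$, let $w_\ell(V)$ be the root number of its Weil--Deligne representation at $\ell$. Including the archimedean factor,
\[
w(V)=(-1)^{\dim V/2}\,\widehat w_p(V)\prod_{\ell\ne p}w_\ell(V).
\]
Over $K$ we have $w(V)=w(\Ind_K^\Q V)$, by inductivity of the global product of local constants. Thus $\delta$ is multiplicative in direct sums and invariant under induction.

The \emph{Witt group} $W(K)$ is the $\mathbf F_2$-vector space on the irreducible symplectic representations of $G_K$ over $\overline{\mathbf F}_p$. The class $[V]$ records their multiplicities in $\overline V$. It vanishes exactly when $\overline V{}^{\rm ss}\simeq X\oplus X^*(1)$ for some $X$.

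\begin{lemma}[Solomon--Dress induction]\label{lem:dress}
Let $F'/F$ be Galois with group $G$. Every $x\in W(F)$ is a sum of classes $\Ind_{F'^H}^F(x|_{F'^H})$, with $H\subset G$ solvable of order prime to $p$.
\end{lemma}
\begin{proof}
By Mackey's formula, the characters $\Ind_H^G1$, restricted to $p$-regular elements, span a ring of integer-valued functions, possibly without unit. Let $g$ be $p$-regular, and let $C$ be the odd part of $\langle g\rangle$. Choose $H\ni g$ such that $H/C$ is a Sylow $2$-subgroup of $N_G(C)/C$. Then $f_g:=\Ind_H^G1$ is odd at $g$. So $f:=1-\prod_g(1-f_g)$ lies in the ring and takes only odd values $a$. The identity $\prod_a(f-a)=0$ shows that the ring contains an odd constant. Multiply this relation between Brauer characters by $x$.
\end{proof}

\subsection{Selmer groups}\label{ss:sel}
Let $F$ be totally real, and write $\Sel(W):=H^1_f(F,W)$. Suppose that $W$ is geometric, and that its constituents are pure of weights $\ge-1$ at all finite places. Then $H^2(F_v,W)=0$ for all finite $v$. Moreover $H^1_f=H^1$ for $v\nmid p$, and $H^1_f=H^1_g$ for $v\mid p$. So $\Sel(W)$ consists of all finitely ramified classes that are de Rham above $p$.

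Call $W$ \emph{balanced} if $W$ and $W^*(1)$ have no invariants, and the total number of positive Hodge--Tate weights is $\sum_{v\mid\infty}\dim W^{G_{F_v}}$. Poitou--Tate duality then gives $\dim\Sel(W)=\dim\Sel(W^*(1))$.

The Galois representations of regular algebraic polarized cuspidal representations are pure, and satisfy local--global compatibility at all finite places \cite{BLGGT,Ca}. If such a representation $\rho$ of $G_F$ has Zariski dense image in $\GSp_{2n}$, $n\ge1$, then Newton and Thorne \cite{NT} prove
\begin{equation}\label{eq:NT}
\Sel(\mathfrak{sp}(\rho))=0.
\end{equation}

Fix finite extensions of the $F_v$, $v\mid p$, and an interval of weights. A finite Galois module is \emph{admissible} if, over each of these extensions, it is a subquotient of a lattice in a semistable representation with weights in the interval. By Liu's theorem \cite{Li}, a lattice with admissible finite quotients is itself semistable over these extensions. The same holds with ``crystalline'' in place of ``semistable''.

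\subsection{Limits over auxiliary primes}\label{ss:lim}
We patch with a nonprincipal ultrafilter on the positive integers, as in \cite{Sch}; ``almost all $i$'' refers to it. Given $g\in G_F$ with $\ep(g)=1$, Chebotarev's theorem gives primes $q_i$ of norm $\equiv1\pmod{p^i}$ whose Frobenius elements in $G_{F,S}$ tend to $g$. We call $(q_i)$ an \emph{auxiliary prime with Frobenius $g$}. We also write $q_i$ for the norm, and $\Delta_i$ for the $p$-part of the multiplicative group of the residue field.

Fix a residual representation and finitely many auxiliary primes, and let $Q_i$ be the set of their $i$-th members. Let $\mathfrak G_i$ be the largest quotient of $G_{F,S\cup Q_i}$ that is pro-$p$ over the residual splitting field. These groups have boundedly many generators. They are therefore quotients of one finitely generated, virtually pro-$p$ group. Its pseudodeformation ring is Noetherian, and its universal Cayley--Hamilton algebra is finite over that ring \cite{Ch,WE}.

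Consider Hecke algebras $T_i$ generated by characteristic polynomials of Galois elements and by boundedly many other elements. They are quotients of one Noetherian ring. The $T_i$-algebras $\R_i$ spanned by $G_F$ in the product of the associated Galois representations are quotients of one finite algebra over it. A sequence of quotients of a fixed object has a limit, because each finite level is constant for almost all $i$. We obtain $\mathfrak G_\infty$, $T_\infty$ and $\R_\infty$.

For a finite module, $H^1(\mathfrak G_\infty,-)=H^1(G_{F,S\cup Q_i},-)$ for almost all $i$. So Poitou--Tate duality passes to the limit. Each auxiliary prime gives commuting elements $\phi,\sigma\in\mathfrak G_\infty$, the limits of Frobenius and of a tame generator. If $W$ is a representation of $G_{F,S}$, a cocycle sends $\sigma$ into $W^g$. In particular it is unramified at the auxiliary prime if $W^g=0$.

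At an absolutely irreducible point of $T_\infty[1/p]$, the completion of $\R_\infty$ is a matrix algebra \cite{Ch}. Hence the completed local ring carries a representation of $\mathfrak G_\infty$. If the $\R_i$ are admissible, Liu's theorem applies to it.

The existence of congruences will come from the following observation.

\begin{lemma}\label{lem:free}
Let $\Delta$ be a finite abelian group, $M$ a finite free $\OO[\Delta]$-module, and $l\colon M\to\OO$ a nonzero $\Delta$-invariant functional. Let $t$ be an endomorphism of $M$ that kills the eigenspace in $M\otimes\overline\Q_p$ of every nontrivial character of $\Delta$. If $l\circ t=cl$, then $|\Delta|$ divides $c$.
\end{lemma}
\begin{proof}
We have $tM\subset M^\Delta=(\sum_{d\in\Delta}d)M$. Hence $c\,l(M)\subset|\Delta|\,l(M)$.
\end{proof}

\section{Local constants and Witt invariance}\label{s:local}
In this chapter we prove Theorem~\ref{thm:local}, and deduce that $\delta(V)$ depends only on $[V]$. We compare three Lagrangians in local cohomology. One comes from a residual subrepresentation, one from a $(\varphi,\Gamma)$-submodule, and one is the Bloch--Kato subspace.

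\subsection{Orientations}
Let $A$ be a ring with involution in which $2$ is invertible. Let $C$ be a perfect complex in degrees $[0,2]$, with a self-duality of dimension two that is hermitian in degree one. A \emph{Lagrangian} is an isotropic map $L\to C$, with $L$ in degrees $[0,2]$, whose cone is identified with the conjugate dual of $L$. We normalize determinants by $\det(H[-1])=\det H$. A basis $b$ of $\det L$ then gives a basis $\oo(L,b)$ of $\det C$. It is compatible with base change and quasi-isomorphisms, and
\[
\oo(L,ab)=(a/\bar a)\,\oo(L,b).
\]
Over a field with trivial involution we write $\oo(L)$, and put
\[
[L:L']:=(-1)^{h^2(L)+h^2(L')+\dim I/(I\cap I')},
\]
where $I,I'\subset H^1(C)$ are the images of $H^1(L),H^1(L')$.

\begin{lemma}\label{lem:or}
One has $\oo(L)=[L:L']\,\oo(L')$.
\end{lemma}
\begin{proof}
Represent $C$ by a self-dual complex $C^0\to C^1\to C^2$, and $L,L'$ by subcomplexes equal to their orthogonals. Two Lagrangian subspaces of the quadratic space $C^1$ define the same volume exactly when their intersection has even codimension in each. The element $\oo(L)$ is the volume defined by $L^1$, up to a sign depending only on the ranks of the $L^i$.

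Suppose $\operatorname{rk}L^2-\operatorname{rk}L'^2=j\ge0$. Add to $C$ the acyclic complex $P\to P\oplus P^*\to P^*$, with $P$ of rank $j$. Add $P\to P$ to $L$, and $P^*\to P^*$ to $L'$. The ranks now agree, so $\oo(L)/\oo(L')$ is $(-1)^j$ times the relative position of the original $L^1$ and $L'^1$. Finally, the preimage of $I$ in $C^1$ meets $L^1$ in codimension $\operatorname{rk}L^2-h^2(L)$.
\end{proof}

\subsection{The boundary of weight space}
All $(\varphi,\Gamma)$-modules are for $\Q_p$. They are over the Robba ring in a variable $X$, or over $k((X))$. The determinant of such a module $D$ is a character of $\Q_p^\times$, whose value at $-1$ we denote by $s(D)$.

\begin{proposition}\label{prop:boundary}
Let $T$ be a self-dual lattice in a symplectic representation $V$ of $G_{\Q_p}$. Let $D^+\subset D_{\rm rig}(V)$ be a saturated Lagrangian submodule, and $\overline T{}^+\subset\overline T$ a Lagrangian subrepresentation. Then $\oo(R\Gamma(D^+))$ is a basis of $\det R\Gamma(\Q_p,T)$, and its reduction is
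\[
s(D^+)\,s(\overline T{}^+)\;\oo(R\Gamma(\overline T{}^+)).
\]
\end{proposition}
\begin{proof}
Write $\OO[[\Gamma/\mu_{p-1}]]=\OO[[u]]$, where inversion in $\Gamma$ sends $u$ to $-u$. We use the following facts; see \cite[\S3.1, \S\S4.2--4.4]{KPX}, and \cite[\S VI.1]{Co} for lattices and their reductions. The Iwasawa cohomology $C(D)$ is a perfect complex on the open disc $|u|<1$, with fiber $R\Gamma(D)$ at $0$. Near the boundary, $1-\varphi$ identifies it with the $\mu_{p-1}$-coinvariants of $D^{\psi=0}$, placed in degree one. Up to a universal constant, Tate duality becomes the pairing $\{\ ,\ \}$ characterized by
\[
\operatorname{Res}_\Gamma\bigl(f\cdot\{x,y\}\bigr)=\operatorname{Res}\Bigl(\langle fx,y\rangle\frac{dX}{1+X}\Bigr).
\]
These statements also hold in affinoid families.

\emph{Step 1: leading terms.} Fix $r<1$ close to $1$, with $r\notin p^{\Q}$. Let $D_r$ be the restriction of $D$ to the circle $|X|=r$. Let $\gamma_m\in\Gamma$ correspond to $1+p^m$. A nonzero function on the circle $|\gamma_m-1|=r$ of the $u$-disc has a unique dominant monomial $cu^\nu$. We call $\nu$ its winding number, and write $\approx$ for equality of $\nu$ and of $c$ modulo $1+\m$.

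On this circle, $D^{\psi=0}$ is induced from $(1+X)\varphi^m(D_r)\simeq D_r$. There $\gamma_m-1$ acts as $X+(1+X)(\gamma_m-1)$, and the operator norm of the second term tends to zero with $m$. So $f(\gamma_m-1)$ acts as multiplication by $f(X)$, with relative error tending to zero.

It follows that, for a basis $(e_i)$ of $D$ and large $m$, the element $b(D):=\bigwedge_i(1+X)\varphi^m(e_i)$ is a basis of $\det C(D)$ on the circle. A change of basis $M$ multiplies it by a function $\approx(\det M)(\gamma_m-1)$. We always choose $(e_i)$ so that $\varphi$ and $\Gamma$ act on $\bigwedge e_i$ by constants. When $D$ is symplectic, we use a symplectic basis.

The element $\sigma_{-1}\in\Gamma$ acts trivially on coinvariants, and sends $(1+X)\varphi^m(y)$ to $(1+X)^{-1}\varphi^m(\sigma_{-1}y)$. The residue formula therefore shows that the pairing of $(1+X)\varphi^m(x)$ with $(1+X)\varphi^m(y)$ is a universal constant times $\langle x,\sigma_{-1}y\rangle(\gamma_m-1)$, with the same error. Use a symplectic basis adapted to $D^+$. Taking determinants gives
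\begin{equation}\label{eq:symbol}
\oo\bigl(C(D^+),b(D^+)\bigr)\approx\kappa\,s(D^+)\,b(D),
\end{equation}
where $\kappa$ depends only on $m$ and the rank.

All this applies equally over $k((X))$. For a basis of the overconvergent module of a lattice, the estimates are uniform on $r\le|X|\le1$. The ratio of $b(D)$ to an $\OO[[u]]$-basis of $\det C(D)$ is then an integral unit on the whole corresponding annulus. So its dominant monomial reduces to that of its reduction.

\emph{Step 2: the winding number.} Let $\nu(D)$ be the winding number of $\beta/b(D)$, where $\beta$ is a basis of $\det C(D)$ on the disc. We claim that $\nu(D)=0$ for large $m$.

The number $\nu$ is additive in exact sequences. It is unchanged by an unramified twist, since it is locally constant in the twisting parameter, which varies in a connected annulus. For a lattice it equals the number attached to the reduction, by Step~1. The slope filtration and a twist reduce the claim to \'etale modules, and hence to irreducible mod-$p$ representations. These are induced from characters of unramified extensions, so they have crystalline lifts, which are trianguline.

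We are reduced to rank one, with $\varphi e=\alpha e$, and we may assume $\alpha\notin p^\Z$. Then $\psi-1$ is surjective, and $1-\varphi$ maps $D^{\psi=1}$ bijectively onto the $\psi=0$ part of the power series submodule. That part is free on $(1+X)e$ over the distribution algebra of $\Gamma$. Hence $\nu=0$.

\emph{Step 3: conclusion.} Let $\oo_0$ be an $\OO[[u]]$-basis of $\det C(T)$, and write $\oo(C(D^+),\beta)=a\,\oo_0$. The function $a$ is a unit on the disc, so its dominant monomial is $a(0)$. Step~2 and \eqref{eq:symbol} give $a(0)\approx\kappa\,s(D^+)\,b(D)/\oo_0$. The same formula holds over $k[[u]]$ with $\overline T{}^+$ in place of $D^+$. Compare the two, using the last statement of Step~1.
\end{proof}

\subsection{The Bloch--Kato Lagrangian}
For a de Rham module $D$, put $t_D:=D_{\rm dR}(D)/\operatorname{Fil}^0$. The complex $C_f(D):=[D_{\rm cris}(D)\to D_{\rm cris}(D)\oplus t_D]$ computes $H^0$ and $H^1_f$. It is a Lagrangian when $D$ is symplectic. The following computation is close to those in \cite{Ne07,PX}.

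\begin{lemma}\label{lem:BK}
Let $V$ be symplectic and de Rham of dimension $2d$. Let $D^+\subset D=D_{\rm rig}(V)$ be a saturated Lagrangian submodule. Then
\[
[C_f(D):R\Gamma(D^+)]=(-1)^d\,\widehat w_p(V)\,s(D^+).
\]
\end{lemma}
\begin{proof}
Put $D^-:=D/D^+$ and $t:=\dim t_{D^+}$. Let $Y$ be the cokernel of $D_{\rm cris}(D)\to D_{\rm cris}(D^-)$, and put $y:=\dim Y^{\varphi=1}$. The exact sequence
\[
0\to C_f(D^+)\to C_f(D)\to C_f(D^-)\to[Y\xrightarrow{1-\varphi}Y]\to0
\]
shows that the kernel of $H^1_f(D)\to H^1_f(D^-)$ has dimension $t+y+h^0(D)-h^0(D^-)$. Also $\dim H^1_f(D)=d+h^0(D)$ and $h^2(D^+)=h^0(D^-)$. So the left side is $(-1)^{d+t+y}$.

The monodromy operator defines a nondegenerate $\varphi$-invariant symmetric form $\langle Nx,x'\rangle$ on $Y$. Hence $\det(-\varphi|Y)=(-1)^y$. This determinant is the discrepancy between the root number of $D$ and that of $D^+\oplus D^-$. The latter is the value at $-1$ of the determinant of the Weil representation of $D^+$. Thus
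\[
w_p(V)=(-1)^{y+\sum h}\,s(D^+),
\]
where $h$ runs over the weights of $D^+$. The weights of $D$ are the numbers $h$ and $1-h$. Each pair contributes $h+\max(h,1-h)-1$ to the exponent in $\widehat w_p(V)$, and this is odd exactly when $h\ge1$. Therefore $\widehat w_p(V)=(-1)^{y+t}s(D^+)$.
\end{proof}

\subsection{Proof of the compatibility}
We use three known results.
\begin{enumerate}
\item[(i)] Let $V,V'$ be geometric symplectic representations of $G_\Q$, with self-dual lattices whose reductions are isometric. Then $\chi_{1/2}(V)-\chi_{1/2}(V')$ is the sum over all primes $\ell$ of the local numbers $\dim\cF_T/(\cF_T\cap\cF_{T'})$ \cite{MR,Ne15}.
\item[(ii)] For $\ell\neq p$, the sign of the local number is $w_\ell(V)w_\ell(V')$ \cite{Ne15}.
\item[(iii)] One has $\delta=1$ for every cuspidal Hilbert eigenform of parallel weight two and trivial central character \cite{Ne18}.
\end{enumerate}

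\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $d(T,T')$ be the ratio of the two sides. It is multiplicative in direct sums. Let $\mathcal W$ be the Witt group of symplectic representations of the Weil group of $\Q_p$, and let $\{V\}\in\mathcal W$ be the class of the Weil representation of $V$.

Suppose first that $\{V\}=\{V'\}$. Put $\mathbf T:=T\oplus T'$, with the pairing negated on $T'$, and let $2n$ be the rank of $T$. A maximal isotropic Weil--Deligne subrepresentation of $V\oplus V'$ is Lagrangian. Indeed, its orthogonal modulo itself has no isotropic subobject, so it is a sum of distinct symplectic irreducibles, and its class is zero. By \cite{Be} we obtain a Lagrangian $D^+$. The diagonal $\overline T$ is Lagrangian in $\overline{\mathbf T}$, and $s(\overline T)=(-1)^n$.

In a self-dual model of $R\Gamma(\Q_p,\mathbf T)$, take the subcomplex formed by $C^0$ and the preimage of $H^1_f$. It is a Lagrangian with generic fiber $C_f$. Its reduction $L$ has $h^2=0$ and image $\cF_T\oplus\cF_{T'}$. Lemmas~\ref{lem:or} and~\ref{lem:BK} and Proposition~\ref{prop:boundary} give
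\[
[L:R\Gamma(\overline T)]=(-1)^n\,\widehat w_p(V)\,\widehat w_p(V').
\]
By definition, the left side is $(-1)^{h^2(\overline T)+\dim\cF_T\cap\cF_{T'}}$. Since $\dim\cF_T=n+h^2(\overline T)$, we get $d(T,T')=1$.

It now suffices to show that $\mathcal W$ is generated by the classes $\{V\}-\{V'\}$ of pairs with $d=1$. By symplectic induction \cite{Ma}, $\mathcal W$ is generated by the $\Ind_L^{\Q_p}\theta$. Here $L/L_0$ is a quadratic extension of $p$-adic fields, and $\theta$ restricts on $L_0^\times$ to its quadratic character.

Choose a CM extension $\cK/F$ with $\cK\otimes\Q_p=L$ and $F\otimes\Q_p=L_0$. Characters of the compact group $\mathbf A_\cK^\times/\cK^\times\mathbf A_F^\times$ can be prescribed at $p$ and at infinity. So, for any CM type, $\theta$ is the local component of a Hecke character $\psi$ that defines a form as in (iii). Suppose that $\psi\xi$ also defines such a form, and that the $p$-adic avatar of $\xi$ is residually trivial. By (i)--(iii), the inductions of $\psi$ and $\psi\xi$ to $\Q$ form a pair with $d=1$.

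Taking $\xi$ of $p$-power order reduces us to tame $\theta$. An irreducible tame representation of dimension two is induced from the unramified quadratic extension, so we may assume that $L/L_0$ is unramified. Fix an embedding $\iota$ in the CM type. Let $\xi_0$ be anticyclotomic and trivial at $p$, with the infinity type that replaces $\iota$ by its conjugate. Let $\xi$ be its quotient by the Teichm\"uller lift of its reduction. The local component of $\xi$ generates the tame characters of $L^\times/L_0^\times$. Repeating this step, with a new $\psi$ each time, reduces us to unramified $\theta$. Its induction is hyperbolic.
\end{proof}

\begin{corollary}[Witt invariance]\label{cor:witt}
If $V,V'$ are geometric symplectic representations of $G_K$ with $[V]=[V']$, then $\delta(V)=\delta(V')$.
\end{corollary}
\begin{proof}
We may take $K=\Q$. After a ramified extension of $E$, a symplectic representation has a self-dual lattice with semisimple reduction. To see this, choose $T$ with $\m T^\vee\subset T\subset T^\vee$ and replace it by $T+\m^{1/2}T^\vee$. Then rescale along a self-dual composition series of the reduction by small fractional powers of $\m$. Isomorphic semisimple symplectic representations are isometric over $\overline k$. So (i), (ii) and Theorem~\ref{thm:local} show that $\delta(V)$ depends only on $\overline V{}^{\rm ss}$.

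For an Artin representation $A$, put $H(A):=A\oplus A^*(1)$, and let $A^\pm$ be the eigenspaces of complex conjugation. Dirichlet's unit theorem gives $\chi_{1/2}(H(A))\equiv\dim A^+$. Reciprocity gives $w(H(A))=(-1)^{\dim A+\dim A^-}$. So $\delta(H(A))=1$. By Brauer's theorem, every mod-$p$ representation is the reduction of a virtual Artin representation. Hence $V\oplus V'\oplus H(A)$ and $H(A')$ have the same semisimplified reduction for suitable $A,A'$.
\end{proof}

\section{Automorphic generation of the Witt group}\label{s:aut}
We construct lifts in \S\ref{ss:lift}, prove a lifting theorem in \S\ref{ss:alt}, and find automorphic approximations in \S\ref{ss:dwork}. These are combined in \S\ref{ss:gen}.

\subsection{Lifting after base change}\label{ss:lift}
In this subsection $\OO$ is unramified over $\Z_p$, and $\g:=\mathfrak{sp}_{2n}(\OO)$. Let $F$ be totally real, let $S$ contain the primes above $p$, and let $\overline\rho\colon G_{F,S}\to\GSp_{2n}(k)$. Suppose given lifts $\rho_v$ over $\OO$ for $v\in S$.

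\begin{lemma}\label{lem:soft}
For every $N$ there are a tower $F_1/F$ of cyclic extensions of degree $p$, split at $S$, and a lift $r\colon G_{F_1,S}\to\GSp_{2n}(\OO/p^N)$ that is strictly equivalent to $\rho_v\bmod p^N$ above each $v\in S$. The tower can be chosen linearly disjoint from any given finite extension.
\end{lemma}
\begin{proof}
Suppose that $r$ is constructed modulo $p^j$, over a field that we again call $F$. Put $M:=\g/p$ and $K:=F(\overline\rho,\zeta_p)$. By Chebotarev's theorem, a class in $H^1(F,M^*(1))$ that vanishes at almost all primes split in $K$ is inflated from $\Gal(K/F)$. Over an extension of degree $p$ disjoint from $K$, the inflated classes are restrictions from $F$, so corestriction kills them. We make three such cyclic extensions, using the Grunwald--Wang theorem.

The obstruction to lifting modulo $p^{j+1}$ is locally trivial. Under Poitou--Tate duality, restriction is dual to corestriction. So the obstruction dies in a first extension split at $S$. We obtain a lift that is unramified outside some finite set $S'\supset S$.

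At $v\in S'$ this lift differs by a class $z_v\in H^1(F_v,M)$ from the desired local lift, which is unramified if $v\notin S$. After a second extension split at $S'$, the family $(z_v)$ is orthogonal to the inflated classes. By duality it comes from a global class that ramifies outside $S'$ only at primes split in $K$. Modify the lift by this class.

The new ramified primes have norm $\equiv1\pmod p$, and their inertia images have order $p$. A third extension, ramified at these primes and split at $S$, removes the ramification.
\end{proof}

Write $\Sp(p^a)$ for the principal congruence subgroup of $\Sp_{2n}(\OO)$, and fix a group $H:=\Sp(p^2)\cdot(1+p^a\Z_p)$. A tame local representation at a prime of norm $q$ has \emph{transvection type} if Frobenius acts by $q$ on some line, and inertia acts by transvections along that line, possibly trivially.

\begin{proposition}\label{prop:exact}
Suppose that $\rho_v$ is potentially crystalline with regular weights for $v\mid p$, and has finite inertia image of order prime to $p$ for $v\nmid p$. For every $N$ there is $N_1$ with the following property.

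Let $(F_1,r)$ be as in Lemma~\ref{lem:soft}, modulo $p^{N_1}$, and suppose that the image of $r$ contains that of $H$. Then there are a nonempty finite set $Q$ of primes, avoiding any given finite set, and $\rho\colon G_{F_1,S\cup Q}\to\GSp_{2n}(\OO)$ such that:
\begin{enumerate}
\item[(a)] $\rho\equiv r\pmod{p^N}$;
\item[(b)] $\rho$ has transvection type at $Q$, and is potentially unramified at the other primes not above $p$;
\item[(c)] above $v\mid p$, a conjugate of $\rho$ lies in a polydisc of potentially crystalline lifts centered at $\rho_v$, all congruent to $\rho_v$ modulo $p^N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Constants $O(1)$ depend only on $H$. We choose $M$ large in terms of them, and then $N_1$ large.

\emph{Local conditions.} At $v\nmid p$ use the lifts with the given inertial type. At $v\mid p$ use the potentially crystalline lifts with the given type and weights. These spaces are smooth at $\rho_v$, of dimensions $\operatorname{rk}\g$ and $\operatorname{rk}\g+n^2[F_v:\Q_p]$ \cite{Ki,BG}. The implicit function theorem gives a polydisc about $\rho_v$ and a saturated module $Z_v\subset Z^1(F_v,\g)$ containing the coboundaries. For large $m$, the reductions modulo $p^{m+M}$ of its points, above a given reduction modulo $p^m$, form a torsor under $Z_v/p^M$; compare \cite[\S4]{FKP}. Let $\cL_v\subset H^1(F_v,\g/p^M)$ be the image of $Z_v$.

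Fix a diagonal $t\in H$ over $\Z_p$, with multiplier $\mu$ and first entry $\mu$. We require that no root takes the value $1$ on $t$, and that only the corresponding long root $\alpha$ takes the value $\mu$. At a prime $q$ with $r(\mathrm{Frob}_q)=t$, use the lifts of transvection type. They form a smooth space of dimension $\operatorname{rk}\g$, and the radius of the polydisc depends only on $t$. Up to index $O(1)$, the group $\cL_q$ consists of the classes whose value on Frobenius has toral component in $\ker\alpha$, and whose value on inertia lies in $\g_\alpha$. Start with one such prime in $Q$.

\emph{Reducing the dual Selmer group.} Let $\Sel$ and $\Sel^\perp$ be the Selmer group of $\g/p^M$ and its dual. The local conditions are balanced, since complex conjugation fixes a submodule of $\g$ of rank $n^2$. Apply the Greenberg--Wiles formula modulo $p^j$. Because the $Z_v$ are saturated, it shows that $\Sel[p^j]$ and $\Sel^\perp[p^j]$ have the same length up to $O(1)$, for all $j\le M$. So if $\Sel^\perp$ contains a class $y$ of order $p^M$, then $\Sel$ contains a class $x$ of order $p^{M-O(1)}$.

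The classes inflated from the image of $r$ are killed by $p^{O(1)}$. For $\g(1)$ this follows from the scalars in $H$. For $\g$ it follows from Lazard's comparison and the vanishing of Lie algebra cohomology. By irreducibility of $\g[1/p]$, the values of $x$ on $\ker r$ span a module containing $p^{O(1)}\g/p^M$, and likewise for $y$.

A group is not the union of two cosets of subgroups of index at least $3$. So there is $g$ with $r(g)=t$ for which both the $\alpha$-value of the toral component of $x(g)$ and the pairing of $y(g)$ with $\g_\alpha$ have order $p^{M-O(1)}$. Add to $Q$ a prime $q$ with this Frobenius.

Replacing the unramified condition at $q$ by its intersection with $\cL_q$ lowers the length of $\Sel$ by $M-O(1)$, because of $x$. Replacing it by its sum with $\cL_q$ raises the length by $O(1)$, by duality and because of $y$. So the condition $\cL_q$ lowers the length by $M-O(1)>0$. The process therefore stops, and then $p^{M-1}$ kills $\Sel^\perp$.

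\emph{Successive approximation.} Suppose given a lift modulo $p^m$, $m\ge N_1$, satisfying the local conditions. The obstruction to lifting it modulo $p^{m+M}$ within these conditions lies in the dual of $\Sel^\perp$. Its multiple by $p^{M-1}$ is the obstruction to lifting from $p^{m-M+1}$ to $p^{m+1}$, and this multiple is zero. The resulting lifts converge to $\rho$.
\end{proof}

\subsection{Automorphy lifting by approximation}\label{ss:alt}
Let $\cK/F$ be a CM extension, unramified at the finite places, with $4\mid[F:\Q]$. Let $S$ be a finite set of primes that contains those above $p$ and splits in $\cK$. Let $x\colon G_{F,S}\to\mathcal G_m(\OO)$ be a totally odd polarized representation in the sense of \cite{CHT}, residually trivial at $S$. We also write $x$ for the underlying representation of $G_\cK$, and suppress the fixed twist that normalizes the multiplier. The reduction $\overline x$ may be reducible.

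Let $\mathcal A$ be a set of pairs $(g,\alpha)$, where $g\in G_\cK$, $\ep(g)=1$, and $\alpha$ is a simple eigenvalue of $\overline x(g)$. Let $e_{g,\alpha}\in M_m(\OO)$ be the corresponding projector for $x(g)$. We call $(x,\mathcal A)$ \emph{$c$-large} if:
\begin{enumerate}
\item[(L1)] there is $g\in G_\cK$ with $x(g)$ scalar and $\ep(g)\not\equiv1\pmod{p^{c+1}}$;
\item[(L2)] the $\OO$-span of the $e_{g,\alpha}$ contains $p^cM_m(\OO)$.
\end{enumerate}

A \emph{Taylor--Wiles datum} $\mathcal Q$ consists of finitely many auxiliary primes split in $\cK$, each with a set of simple eigenvalues of its residual Frobenius. Let $|\mathcal Q|$ be the total number of eigenvalues. A \emph{$\mathcal Q$-lift} is a lift of $\overline x$ to $\mathfrak G_\infty$, with the multiplier of $x$. At each auxiliary prime it must be the sum of an unramified representation and of characters lifting the chosen eigenvalues.

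We consider two cases: crystalline of a fixed regular weight, with $\Lambda:=\OO$; and ordinary, with $\Lambda$ the Iwasawa algebra of weights. For $v\mid p$, let $X_v$ be the rigid space of crystalline lifts \cite{Ki}, respectively of triangular lifts with their weight \cite{Ge}. The first is smooth. The second is smooth where the diagonal characters are distinct on inertia and no ratio is $\ep$. For the other $v\in S$, let $X_v$ be the space of all lifts; it is smooth at pure points. At these smooth points
\begin{equation}\label{eq:dim}
\dim\prod_{v\in S}X_v=m^2|S|+[F:\Q]\binom m2+\dim\Lambda[1/p].
\end{equation}
Let $X_v(N)\subset X_v$ be the locus of lifts congruent to $x$ modulo $p^N$.

Take algebraic modular forms on the definite unitary group, with a fixed sufficiently small level at the primes of $S$ not above $p$. At an auxiliary prime with $j$ chosen eigenvalues, use the kernel of the map to $\Delta_i^j$ on the parahoric subgroup of type $(1,\dots,1,m-j)$. Localize at $\overline x$ and at the chosen eigenvalues.

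We recall the standard properties of these spaces \cite{CHT,Ge,Th12}; their proofs do not use residual irreducibility. They are free over the diamond group ring of $\Lambda$. Their Galois representations have the required shape at the auxiliary primes, with inertia given by the diamond operators. Since the eigenvalues are simple, the diamond coinvariants have the same rank and the same eigensystems as the space without auxiliary level. Consequently $T_\infty$ acts with nilpotent kernel on a finite free module over $\Lambda[[\Z_p^{|\mathcal Q|}]]$.

Call a $\mathcal Q$-lift \emph{automorphic} if, for some level at $S$, its characteristic polynomials, weight and diamond characters define a point of $T_\infty$. This property persists when $\mathcal Q$ is enlarged. Nakayama's lemma gives two further facts. In the crystalline case, an automorphic $\mathcal Q$-lift with trivial diamond characters comes from a classical form. In the ordinary case, an automorphic $\mathcal Q$-lift of dominant weight is a point of the limit of the classical Hecke algebras of that weight.

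\begin{proposition}\label{prop:alt}
Let $(x,\mathcal A)$ be $c$-large, let $j>2c$, and put $N:=j+2c+1$. Let $y\equiv x\pmod{p^N}$ be an automorphic $\mathcal Q$-lift whose local components $y_v$ are smooth points of the kinds listed above. Let $C_v$ be the irreducible component of $X_v(N)$ through $y_v$. After enlarging $\mathcal Q$ by pairs from $\mathcal A$, the following hold.
\begin{enumerate}
\item[(a)] Any points $z_v\in C_v$ are, up to conjugacy, the local components of an automorphic $\mathcal Q$-lift $z\equiv x\pmod{p^j}$.
\item[(b)] If $x_v\in C_v$ for all $v\in S$, then $x$ is automorphic.
\end{enumerate}
\end{proposition}
\begin{proof}
The dual Selmer group consists of the classes $\xi\in H^1(G_{F,S},\ad x(1)\otimes E/\OO)$ with $\operatorname{tr}(e_{g,\alpha}\xi(g))=0$ for the pairs in $\mathcal Q$. Suppose that $p^{2c}\xi\ne0$. By (L1), inflated classes are killed by $p^c$. So $p^c\xi(h)\neq0$ for some $h\in G_\cK$ with $x(h)$ scalar and $\ep(h)=1$. By (L2), $\operatorname{tr}(e_{g,\alpha}\xi(h))\ne0$ for some $(g,\alpha)\in\mathcal A$. Thus $g$ or $hg$ removes $\xi$; we regard $\mathcal A$ as stable under such $h$. By the descending chain condition, we may assume that $p^{2c}$ kills the dual Selmer group.

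Let $R$ be the universal ring of $\mathcal Q$-lifts with frames at $S$, without conditions at $S$. Consider its cotangent module at $x$, relative to the local lifting rings $R_v^\square$. By Poitou--Tate duality, as in \cite[Lemma~2.3.4]{CHT}, it has rank $d:=|\mathcal Q|-[F:\Q]\binom m2$. Its torsion is a quotient of the dual Selmer group. So there is a map
\[
R_0:=\Bigl(\widehat\bigotimes_{v\in S}R_v^\square\Bigr)[[t_1,\dots,t_d]]\longrightarrow R
\]
for which the augmentation ideals at $x$ satisfy $p^{2c}I\subset I_0R+I^2$.

Let $Y_a$ generate $I$ and $Z_b$ generate $I_0$. On the domain $|Y_a|\le|p|^j$, $|Z_b|\le|p|^N$, divide these relations by $p^{2c+j}$. They say that $Y_a/p^j\equiv0\pmod p$. Hence this domain is a \emph{closed subspace} of the domain $|Z_b|\le|p|^N$ for $R_0$. The radii do not depend on the number of variables.

Impose the conditions $X_v$ on this domain, and let $Z$ be the closed subspace where the lift is automorphic. It is a closed subspace of $\prod X_v(N)\times\mathbf B^d$, where $\mathbf B^d$ is a polydisc.

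The lift $y$ is absolutely irreducible by (L2). By \S\ref{ss:lim}, the completion of $T_\infty$ at $y$ carries a representation, which is polarized by Schur's lemma. It satisfies the local conditions. In the crystalline case this is Liu's theorem. In the ordinary case, and at the auxiliary primes, the required flag or splitting comes from polynomial identities in the $\R_i$, because the relevant characters are distinct at $y$. Adding the frames, we find that $Z$ has dimension at least $\dim\Lambda[1/p]+|\mathcal Q|+m^2|S|$ at $y$.

By \eqref{eq:dim}, this is the dimension of the ambient space, which is smooth at $y$. So $Z$ contains $\prod C_v\times\mathbf B^d$. This proves (a). It also proves (b), since $x$ is the only point of the domain above $((x_v),0)$.
\end{proof}

\subsection{The Dwork family}\label{ss:dwork}
Let $\ell_0>2n+1$ be a prime different from $p$, and let $\OO$ be a completion of $\Z[\zeta_{\ell_0}]^+$ above $p$.

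\begin{proposition}\label{prop:dwork}
Let $F\supset\Q(\zeta_{\ell_0})^+$ be totally real and Galois over a subfield $F_1$. Let $\rho\colon G_F\to\GSp_{2n}(\OO)$, $n\geq2$, have image containing $H$. Let $Q$ be a nonempty finite set of primes not dividing $p\ell_0$.

For large $N$, there are a totally real extension $F'/F$ and a cuspidal automorphic representation $\rho'\equiv\rho|_{G_{F'}}\pmod{p^N}$ that is ordinary above $p$, potentially of transvection type above $Q$, and potentially unramified elsewhere. The field $F'$ can be chosen Galois over $F_1$, and linearly disjoint over $F$ from a given finite extension.
\end{proposition}
\begin{proof}
We use the symplectic local system of rank $2n$ on $\mathbf P^1\setminus(\mu_{\ell_0}\cup\{\infty\})$ of \cite[\S\S4--5]{BLGHT}, twisted to have multiplier $\ep$. Its fibers belong to pure, regular, odd compatible systems. Its local monodromy is a transvection at $\mu_{\ell_0}$ and regular unipotent at $\infty$. It has good reduction away from $\ell_0$, and the fiber at $0$ is potentially abelian. Its geometric monodromy is $\Sp_{2n}(k)$ modulo $p$, and hence is $\Sp_{2n}(\OO)$ \cite{Va}.

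Let $C$ be the cover that parametrizes isometries with $\rho\bmod p^N$. It is geometrically connected. It has real points at all real places, because involutions with multiplier $-1$ are conjugate. Let $\mathfrak X_\infty$ and $\mathfrak X_1$ be its cusps above $\infty$ and above $\mu_{\ell_0}$. For a small positive $r\in|\overline F{}_v^\times|$, choose Galois-stable sets $E_v\subset C(\overline F_v)$ as follows:
\begin{itemize}
\item at real places, a compact arc of real points;
\item above $p$, the points with $r\le|1/t|\le|p|$;
\item at $v\in Q$, the points with $r\le|t^{\ell_0}-1|\le|\varpi_v|$;
\item above $\ell_0$, the preimage of a small disc about $0$ on which the local system is geometrically constant;
\item elsewhere, the points with $|t^{\ell_0}-1|=1$.
\end{itemize}
At finitely many large primes of the last kind we require $F_v$-rational points. Such points exist by the Weil bounds, and a suitable choice of these primes ensures the linear disjointness.

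Rumely's Fekete--Szeg\H o theorem with local rationality conditions \cite[Theorem~0.3]{Ru} applies to sets of these kinds. If their global Green's matrix relative to the cusps is negative definite, it gives an algebraic point all of whose conjugates lie in $E_v$, for every $v$. As $r\to0$ the sets increase, so the entries of the matrix decrease. The off-diagonal entries are nonnegative, hence bounded. The diagonal entries tend to $-\infty$: above $p$ for $\mathfrak X_\infty$, and at $Q$ for $\mathfrak X_1$. So the matrix is negative definite for small $r$.

Let $\rho'$ be the fiber at the resulting totally real point. Its ramification away from $p$ is as stated, by specialization of tame monodromy. It is absolutely irreducible, since $N$ is large. Patrikis and Taylor \cite[Theorem~2.1]{PT} show that a pure, regular, odd, polarized compatible system becomes automorphic over a totally real extension with the required Galois and disjointness properties. The automorphic representation has weight zero and is a twist of Steinberg above $p$. It is therefore ordinary, as in the proof of \cite[Theorem~3.1.2]{BLGGT}.
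\end{proof}

\subsection{Proof of Theorem~\ref{thm:gen}}\label{ss:gen}
Each field extension below is chosen linearly disjoint from a sufficiently large finite extension. This ensures that the images of the representations already constructed do not shrink.

\emph{Step 1: the residual representation.} Given a class in $W(\Q)$, choose a totally real Galois extension whose completions trivialize it at $p$ and at the ramified primes. By Lemma~\ref{lem:dress}, it suffices to treat a class over a totally real field $F$ whose local images at these primes have order prime to $p$.

Represent the class by a sum of distinct symplectic irreducibles. Add summands $\chi_j\oplus\chi_j^{-1}\omega$, where the $\chi_j$ are independent characters of large prime order. We obtain $\overline\rho$ of dimension $2n$, with $n\ge7$, $n\equiv3\pmod4$ and $p\nmid n$. It satisfies Definition~\ref{def:good}(d). There is also $g_0$ with $\ep(g_0)=1$ such that $\overline\rho(g_0)$ has a simple eigenvalue $\alpha\neq\pm1$.

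At $v\mid p$, the restriction of $\overline\rho$ is tame and semisimple. It is therefore a sum of representations $\Ind_{K'}^{F_v}\overline\chi$, with $K'/F_v$ unramified. Choose $\ell_0$ so that the unramified ring $\OO$ of \S\ref{ss:dwork} has a large enough residue field. Choose a totally real Galois extension $F_0/F$ that contains $\Q(\zeta_{\ell_0})^+$ and whose completions contain the fields $K'$.

\emph{Step 2: local lifts.} At ramified $v\nmid p$, take the Teichm\"uller lift twisted by $\langle\ep\rangle^{1/2}$. Add to $S$ some primes split in $F_0(\overline\rho,\zeta_{p^2})$, with unramified lifts whose Frobenius elements generate $1+p\g$ modulo $p^2$. Commutators and $p$-th powers show that the image of $G_{F_0F_1}$ under any resulting lift contains $\Sp(p^2)$. It therefore contains a group $H$ as in \S\ref{ss:lift}, which is independent of the later choices.

Let $\lambda_1<\dots<\lambda_n$ be positive elements of $\frac12+\Z$, to be specified. At $v\mid p$, lift each summand to $\Ind(\widetilde\chi\,\langle\ep\rangle^{1/2}\xi)$, where $\widetilde\chi$ is the Teichm\"uller lift. Here $\xi$ factors through the norm to the maximal absolutely unramified subfield of $K'$. On that field it is trivial on $p$, and equals $\prod_\iota\langle\iota(\cdot)\rangle^{\lambda_\iota}$ on units.

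Above each embedding of $F_v$, distribute the exponents $\pm\lambda_1,\dots,\pm\lambda_n$ among the pairs formed by a summand and an embedding $\iota$, with opposite signs on dual pairs. We obtain a symplectic potentially crystalline lift $\rho_v$ over $\OO$, with weights $\frac12\pm\lambda_i$. Over the completions of $F_0$ it is a sum of characters.

\emph{Step 3: two characters.} Let $\cK_0$ be the compositum of $F_0$ with an imaginary quadratic field split at $p$. Let $M_0$ be the compositum of $\cK_0$ with a totally real cyclic field of degree $2n$, split at $p$. Let $\theta_0$ be an anticyclotomic character of $M_0$ of large prime order $\ell$. Making it ramify at just one conjugate pair above a suitable split prime, we arrange that $\Ind\overline\theta_0$ takes every value in $\mu_\ell^{2n}$ on the kernel of $(\overline\rho,\ep)$.

For each conjugate pair of embeddings $\iota,\bar\iota$ of $M_0$, fix an anticyclotomic algebraic character $\xi_\iota$ with pro-$p$ image, whose only nonzero weights are $1$ at $\iota$ and $-1$ at $\bar\iota$. We use two algebraic characters $\theta,\theta'$ of the form $\theta_0\langle\ep\rangle^{1/2}\prod\xi_\iota^{a_\iota}$, with $a_\iota\in\frac12+\Z$.

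For $\theta'$, choose the $a_\iota$ so that, above $p$, the characters in $\Ind\theta'$ have the same labelled weights as those in $\rho_v$. For $\theta$, choose them so that these characters have the parallel weights $\frac12\pm\lambda'_j$. We require the $\lambda_i$ and the $\lambda_j'$ to be spaced as in Definition~\ref{def:good}, and all sums $\pm\lambda_i\pm\lambda'_j$ to be distinct.

\emph{Step 4: largeness.} Let $\rho$ be a lift whose image contains $H$. We claim that $\rho$ and $\rho\otimes\Ind\theta$ are $c$-large, with $c$ independent of $\rho$ and of the weights.

For (L1), take $g$ in the domain of $\theta$ with $\rho(g)$ scalar, and multiply it by its conjugate under complex conjugation. The anticyclotomic characters are trivial on the product.

For (L2), use the $g$ with $\ep(g)=1$ for which $\overline\rho(g)$ is conjugate to $\overline\rho(g_0)$, and for which $\alpha\beta$ is a simple residual eigenvalue of the tensor product for every eigenvalue $\beta$ of $\Ind\overline\theta(g)$. Since $p\nmid2n$ and $\ell$ is large, in each coset of $G_{M_0}$ most translates by $\mu_\ell^{2n}$ qualify. So the matrices $\Ind\theta(g)$, and therefore their eigenprojectors, span the full matrix ring.

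The second derived group acts trivially on $\Ind\theta$, and its image under $\rho$ contains $\Sp(p^8)$. The projector $e_{g,\alpha}$ for $\rho(g)$ is the projector attached to a hyperbolic pair of vectors. It has nonzero components in all three constituents of $M_{2n}$ under $\Sp_{2n}$. So its conjugates span a lattice containing $p^{O(1)}M_{2n}(\OO)$. This proves (L2) for both representations.

Put $N':=4c+2$ and $N:=N'+2c+1$. Now choose the $\lambda_i$ and $\lambda'_j$ so divisible by $p$ that $\theta\equiv\theta'\pmod{p^N}$.

\emph{Step 5: the lift and its approximation.} Lemma~\ref{lem:soft} and Proposition~\ref{prop:exact} give $F_1$, $\rho$ and $Q$. Proposition~\ref{prop:dwork}, applied over $F_0F_1$, gives $F'$ and $\rho'$. We will show that $\rho|_{G_{F'}}$ is automorphic.

By solvable descent we may pass to a solvable CM extension as in \S\ref{ss:alt}. We arrange that $\rho,\rho',\Ind\theta,\Ind\theta'$ are unramified outside $S$ and trivial modulo $p^N$ at $S$. We also arrange that $\rho,\theta,\theta'$ are crystalline above $p$, and that $\theta,\theta'$ are unramified away from $p$. At each $v\nmid p$, the representations $\rho$ and $\rho'$ are then both unramified or both of transvection type.

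In either case $\rho_v$ and $\rho'_v$ lie in one irreducible family of lifts that are trivial modulo $p^N$. For transvection type, fix the line. Then Frobenius and the transvection vary independently in polydiscs, and conjugation by $\Sp_{2n}(\overline\Z_p)$ moves the line.

\emph{Step 6: changing the weight.} Let $y$ be a classical point of very regular weight in a Hida family through $\rho'$, sufficiently close to $\rho'$. For $v\nmid p$ we have $\rho'_v\in C_v$, because $\rho'_v$ is a smooth point.

For $v\mid p$, conjugate $y_v$ to triangular form and contract it to its diagonal. Then move the diagonal characters in the polydisc of characters trivial modulo $p^N$, avoiding the proper closed subsets excluded in \S\ref{ss:alt}. This passes only through smooth points, and shows that $(\Ind\theta)_v\in C_v$.

Apply Proposition~\ref{prop:alt}(a) in the ordinary case, with $x=\rho$. It gives an automorphic $\mathcal Q$-lift $z\equiv\rho\pmod{p^{N'}}$. Its local components are $(\Ind\theta)_v$ above $p$, and $\rho'_v$ at the other primes of $S$.

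\emph{Step 7: the tensor product.} Put $x:=\rho\otimes\Ind\theta$ and $y':=z\otimes\Ind\theta'$. They are congruent modulo $p^{N'}$. By the choice of pairs in Step~4, $y'$ is a lift for the Taylor--Wiles datum formed by the eigenvalues $\alpha\beta$.

We check that $y'$ is automorphic in the crystalline case. The lift $z$ is a point of the limit of the reduced algebras $T_i$ of classical ordinary forms of its weight. These forms are crystalline, since no two weights are consecutive. If the tensor product of such a form with $\Ind\theta'$ is irreducible, then it is cuspidal automorphic, by cyclic base change and automorphic induction. It then descends to the unitary group of rank $4n^2$, at a level at $S$ that is independent of $i$.

Let $D$ be a Gram determinant of traces of the tensor product that is nonzero at $y'$; it vanishes wherever the tensor product is reducible. Every relation of the Hecke algebra in rank $4n^2$, multiplied by $D$, vanishes in $T_i$. Passing to the limit shows that $y'$ is automorphic.

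For $v\nmid p$, Step~5 shows that $x_v\in C_v$. For $v\mid p$, Proposition~\ref{prop:exact}(c) and unramified twists of the characters connect the restriction of $\rho$ to $(\Ind\theta')_v$. Exchanging the two tensor factors then connects $x_v$ to $y'_v$ in the smooth space $X_v(N')$.

By Proposition~\ref{prop:alt}(b), $\rho\otimes\Ind\theta$ is automorphic. By \cite[Lemmas~4.2.1 and~4.2.2]{BLGGT}, which remove the induced factor and descend along solvable extensions, so is $\rho|_{G_{F'}}$.

\emph{Step 8: descent.} We have $\Ind_{F_1}^F[\rho]=[\overline\rho]$, because $F_1/F$ is a tower of cyclic extensions of odd degree $p$. By Lemma~\ref{lem:dress}, $[\rho]$ is a sum of inductions of restrictions of $\rho$ to fields $F''$ with $F'/F''$ solvable. These restrictions are automorphic by solvable descent, and so they are good.\qed

\section{The parity of good representations}\label{s:good}
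In this chapter $\rho$ is a good representation of $G_F$, attached to $\pi$.

\begin{theorem}\label{thm:good}
One has $\delta(\rho)=1$.
\end{theorem}

We construct auxiliary Hilbert modular forms in \S\ref{ss:hilb}, collect facts on orthogonal groups in \S\ref{ss:so}, and prove the theorem in \S\ref{ss:eis}.

\subsection{Auxiliary Hilbert modular forms}\label{ss:hilb}
Hilbert eigenforms $f$ have trivial central character. We write $\rho_f$ for the associated symplectic representation, and $\Ad f$ for its trace-zero adjoint.

\begin{proposition}\label{prop:hilb}
Let $\Sigma$ be a finite set of primes containing those above $p$. Let $b=(b_v)_{v\mid\infty}$ be elements of $\frac32+\Z_{\ge0}$. Consider non-CM eigenforms $f$ with Hodge--Tate weights $\frac12\pm b_v$ and $\overline\rho_f^{\,\rm ss}=1\oplus\omega$ that are principal series at every prime of $\Sigma$.
\begin{enumerate}
\item[(a)] If $b_v\ne\lambda_i$ for all $v,i$, there is such a form with $\Sel(\rho\otimes\rho_f^*)=0$.
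\item[(b)] If $|2b_v-\lambda_i|>1$ for all $v,i$, there is such a form with $\Sel(\rho\otimes\Ad f(-1))=0$ and $\dim\Sel(\rho\otimes\Ad f)\le1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a totally definite quaternion algebra that is ramified at a nonempty set of primes outside $\Sigma$. Use maximal level at these primes and at the primes of $\Sigma$ not above $p$. Above $p$ use a principal series type, given by a wildly ramified character. Choose its tame part so that the trivial character occurs in the reduction of the tensor product of the type and the weight. Allow any level at the remaining primes.

The constant function modulo $p$ shows that the set $\mathcal C$ of eigenforms in these spaces with reduction $1\oplus\omega$ is nonempty. Its members are cuspidal, because of their weight. They are non-CM, being Steinberg at some prime.

Put $W(f):=\rho\otimes\rho_f^*$ in case (a), and $W(f):=\rho\otimes(\Ad f\oplus\Ad f(-1))$ in case (b). Its summands are balanced and pure of weight $\ge-1$. They are absolutely irreducible, since $\ker\ep$ has Zariski dense image in $\Sp_{2n}\times\mathrm{SL}_2$. Choose $f\in\mathcal C$ with $\dim\Sel(W(f))$ minimal, and put $\fa:=\Ad f$.

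Suppose that the conclusion fails for $f$. Then some summand $W$ has nonzero classes $x\in\Sel(W)$ and $y\in\Sel(W^*(1))$. If $W\simeq W^*(1)$, we can take them linearly independent.

\emph{Step 1: choice of an auxiliary prime.} The Lie algebra $\fa$ acts on $W$. Define an extension $0\to W\to\mathcal M\to\fa\to0$ by
\[
g(w,X)=\bigl(gw-(gX)\,x(g),\ gX\bigr).
\]
It is de Rham and balanced. By \eqref{eq:NT}, $\Sel(\fa)=\Sel(\fa(1))=0$, so $\Sel(\mathcal M)=\Sel(W)$. By \S\ref{ss:sel}, the local maps $H^1_f(\mathcal M)\to H^1_f(\fa)$ are surjective. It follows that $\Sel(\mathcal M^*(1))\to\Sel(W^*(1))$ is injective, and so it is bijective by dimension. Let $\widetilde y$ be the lift of $y$.

Let $\mathcal N$ be the kernel of $(\rho,\rho_f)$. The quotient $G_F/\mathcal N$ has reductive Lie algebra, so it has no cohomology with values in $W$ or $W^*(1)$. Hence the values of $(x,y)$ on $\mathcal N$ span $W\oplus W^*(1)$. For $h,h'\in\mathcal N$, the commutator $[h,h']$ acts trivially on $\mathcal M$. Up to sign, $\widetilde y([h,h'])$ is the functional
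\[
X\longmapsto\langle Xx(h),y(h')\rangle-\langle Xx(h'),y(h)\rangle
\]
on $\fa$. These functionals span $\fa^*$.

Choose $g\in\ker\ep$ with $\rho_f(g)$ regular semisimple and $W(f)^g=0$. Then $\mathcal M^g\simeq\fa^g$ is a line. Multiplying $g$ by a commutator as above if necessary, we arrange that $\widetilde y(g)$ is nonzero on this line. Let $(q_i)$ be an auxiliary prime with Frobenius $g$.

\emph{Step 2: a deformation of $f$.} Take a sufficiently small level at which $f$ occurs, and add the level with diamond group $\Delta_i$ at $q_i$. Let $T_i$ be the reduced Hecke algebra, localized at $1\oplus\omega$, and let $\mathfrak p_i$ be the prime of $f$. Every element of the Fitting ideal of $\mathfrak p_i$ annihilates $\mathfrak p_i$, so it kills all forms with nontrivial diamond character. Lemma~\ref{lem:free} shows that the length of $\mathfrak p_i/\mathfrak p_i^2$ tends to infinity. This is the easy inequality in Wiles's numerical criterion.

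The number of generators is bounded, so we get a surjection $T_\infty\to\OO[\eta]$ with $\eta^2=0$. It defines a nonzero class $\kappa\in H^1(\mathfrak G_\infty,\fa)$ that is de Rham above $p$. Since $\Sel(\fa)=0$, the value $\kappa(\sigma)$ spans $\fa^g$.

\emph{Step 3: the class $x$ deforms.} Use $\R_i$ under left multiplication in case (a), and its trace-zero part under conjugation in case (b). Tensoring with fixed lattices gives a finite $T_i$-module $\mathbf W_i$ with Galois action. Its fiber at each eigenform $f'$ is $(W(f')^*)^{\mu}$, where $\mu=2$ in case (a) and $\mu=1$ in case (b).

Call a cocycle with values in a finite module admissible if the extension it defines is admissible. This is a left exact functor on admissible modules. Let $X_i$ be the Pontryagin dual of the group of admissible cocycles of $G_{F,S\cup\{q_i\}}$ with values in the Pontryagin dual of $\mathbf W_i$. It has boundedly many generators over $T_i$, and its formation commutes with passage to quotients of $T_i$.

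By Liu's theorem, its fiber at $f'$ has dimension $\mu\,(\dim\Sel(W(f'))+\dim W(f'))$. By minimality this is at least its value $d$ at $f$. Since $T_i$ is reduced and $\OO$-flat, the $(d-1)$-st Fitting ideal of $X_i$ is zero.

In the limit, $X_\infty\otimes E[\eta]$ is generated by $d$ elements, because $W(f)^g=0$. It is therefore free of rank $d$. So every de Rham cocycle with values in $W(f)$ lifts to a de Rham cocycle for the deformation $\kappa$. Write $x+\eta x_1$ for a lift of $x$. Then
\[
\widetilde\kappa(h):=\bigl(x_1(h)-\kappa(h)x(h),\ \kappa(h)\bigr)
\]
is a cocycle with values in $\mathcal M$. It is de Rham above $p$, since it classifies the deformation of the extension defined by $x$.

Apply global reciprocity to $\widetilde\kappa\cup\widetilde y$. The local terms at $S$ vanish, by \S\ref{ss:sel}. The term at the auxiliary prime is a unit times $\langle\widetilde\kappa(\sigma),\widetilde y(g)\rangle$. This is nonzero, a contradiction.
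\end{proof}

\subsection{Definite orthogonal groups}\label{ss:so}
Put $m:=n+4$. Since $2m+1\equiv7\pmod 8$, there is a group $G=\SO_{2m+1}$ over $F$ that is compact at the real places and split at all finite places. We use Arthur's classification \cite{Ar}, as extended to $G$ by Ta\"ibi \cite{Ta}. The results on which \cite{Ar} was conditional are the subject of \cite{AGIKMS,HD}. We need the following statements, in which $S_d$ is the $d$-dimensional representation of $\mathrm{SL}_2$.

\begin{enumerate}
\item[(A1)] An automorphic representation $\Pi$ has a parameter $\psi=\boxplus_j\,\pi_j\boxtimes S_{d_j}$. Here $\pi_j$ is cuspidal, symplectic for odd $d_j$ and orthogonal for even $d_j$. Let $s_j$ act by $-1$ on the $j$-th summand. A member $\Pi$ of the packet is automorphic if and only if, for every $j$,
\[
\prod_v\langle s_j,\Pi_v\rangle=\prod_{d_k\not\equiv d_j\ (2)}\epsilon(\tfrac12,\pi_j\times\pi_k)^{\min(d_j,d_k)}.
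\]
Any one of these conditions follows from the others.
\item[(A2)] At a real place, order the $m$ positive eigenvalues of the infinitesimal character and give them alternating signs. If $d_j=1$, then $\langle s_j,\Pi_v\rangle$ is the product of the signs of the eigenvalues belonging to $\pi_j$; see also \cite{CR}.
\item[(A3)] At a finite place, the packet contains the $L$-packet of the associated Langlands parameter, compatibly with characters \cite[Proposition~7.4.1]{Ar}. Tempered packets and their characters are compatible with parabolic induction.
\item[(A4)] The semisimplified Weil representation of the Langlands parameter is constant on Arthur packets, and is compatible with subquotients of parabolic inductions \cite{Mo,Xu}.
\end{enumerate}

Each $\Pi$ of the weight used below has a semisimple Galois representation $r_\Pi\simeq r_\Pi^*(1)$, formed from those of the $\pi_j$. By (A4), a fixed level above $p$ gives a fixed admissibility condition.

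The first lemma compensates for the fact that the Galois representation of a cuspidal representation need not be known to be irreducible.

\begin{lemma}\label{lem:summand}
If $\rho$ is a constituent of $r_\Pi$, then $\pi$ is a summand of the parameter of $\Pi$.
\end{lemma}
\begin{proof}
Since $2n>8$, the summand that contains $\rho$ is a cuspidal $\pi_1$ with $d_1=1$. Write $r_p(\pi_1)=\rho\oplus\rho_1$, where $\dim\rho_1\le8$ is even, and suppose that $\rho_1\neq0$. Let $H_\ell$ be the identity component of the kernel of the projection from the monodromy group of $r_\ell(\pi)\oplus r_\ell(\pi_1)$ to that of $r_\ell(\pi)$. By Serre's theorem on compatible systems, its rank is independent of $\ell$.

If $H_p$ were trivial, the connected monodromy group would be isogenous to $\Sp_{2n}\times\mathbf G_m$. The first factor acts trivially on $\rho_1$, by dimension. By purity, the second acts by scalars. This contradicts regularity. So $H_\ell\neq1$ for all $\ell$.

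By \cite[Theorem~D]{PT}, $r_\ell(\pi_1)$ is irreducible for some $\ell$. The normal subgroup $H_\ell$ then has no invariants on it. So the zero weight space of $H_\ell$ injects into the sum of the weight spaces of the simple roots. On the other hand, the characteristic polynomials of $r_\ell(\pi)$ divide those of $r_\ell(\pi_1)$. So the zero weight space has dimension at least $2n$ and codimension at most $8$. This is a contradiction.
\end{proof}

The second lemma controls the signs at the ramified primes. For a related use of local Hecke operators, see \cite{Mu}.

\begin{lemma}\label{lem:hecke}
Let $v$ be finite. Let $\phi_0$ and $\tau$ be sums of unitary characters, respectively symplectic of dimension $2$ and orthogonal of dimension $3$. Let $\Pi_{0,v}$ have Langlands parameter $\pi_v\oplus\phi_0\oplus\tau|\cdot|^{1/2}\oplus\tau|\cdot|^{-1/2}$, and nonzero $U_v$-invariants.

There is a Hecke operator $h_v$ of level $U_v$ that acts on $\Pi_{0,v}^{U_v}$ by a nonzero scalar, and that kills every tempered $\Pi_v$ having a parameter $\pi_v\oplus\phi'$ with $\langle s_\pi,\Pi_v\rangle=-1$.
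\end{lemma}
\begin{proof}
Write $\phi'=X\oplus\phi^\flat\oplus X^\vee$, where $\phi^\flat$ is a sum of distinct symplectic irreducibles. Then $\Pi_v\subset X\rtimes\Pi^\flat$, with $\Pi^\flat$ in the packet of $\pi_v\oplus\phi^\flat$ and with the same sign. If $\phi^\flat$ were zero, $s_\pi$ would be central for $\Pi^\flat$ and the sign would be $1$. So $\phi^\flat\ne0$.

Allow arbitrary unramified twists of the irreducible summands of $X$. The $\Pi_v$ with $U_v$-invariants then lie in finitely many algebraic families of induced representations.

Suppose that $\Pi_{0,v}$ is a subquotient of a member of one of them. By (A4), $\phi^\flat$ contains a character tensored with $S_2$. This uses one of the three pairs of exponents $\pm\frac12$. So the Langlands exponents of that member, and hence of all its subquotients, have sum at most $1$. For $\Pi_{0,v}$ the sum is $\frac32$, a contradiction.

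The Hecke algebra is finite over its center. So every simple module killed by the annihilator of these families is a subquotient of one of their members. Hence the annihilator acts nontrivially on $\Pi_{0,v}^{U_v}$. Being a two-sided ideal, it surjects onto the endomorphism ring.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}}\label{ss:eis}
Suppose that $\delta(\rho)=-1$. Let $\Sigma$ consist of the primes above $p$ and those where $\pi$ ramifies.

\emph{Step 1: a nontempered form.} We use the parameter
\[
\psi_0:=\pi\boxplus f_0\boxplus(\tau\boxtimes S_2),\qquad\tau:=\Ad f.
\]
At a real place $v$, its positive eigenvalues are the $\lambda_i$, a number $b_v$ from $f_0$, and $\frac12$ and $a_v\pm\frac12$ from $\tau\boxtimes S_2$, where $a_v$ is odd. We keep $0$, $a_v$, $b_v$ and the $\lambda_i$ at distance at least $3$ from one another. Fix such choices at all real places but one, $v_0$.

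The real signs of $s_\pi$ and $s_{f_0}$ do not depend on $a$, because $a_v\pm\frac12$ are adjacent. Moving $b_{v_0}$ across one $\lambda_i$ changes the sign of $s_\pi$. So we can place $b_{v_0}$ near the middle of $(\lambda_2,\lambda_3)$ or of $(\lambda_3,\lambda_4)$ in such a way that
\begin{equation}\label{eq:arch}
\prod_{v\mid\infty}\langle s_\pi,\Pi_v\rangle=-1.
\end{equation}
Choose $f_0$ by Proposition~\ref{prop:hilb}(a). We will choose $f$ by Proposition~\ref{prop:hilb}(b), principal series at $\Sigma$ and wherever $f_0$ ramifies.

At a finite prime where $f$ is principal series, $\tau_v=\chi\oplus1\oplus\chi^{-1}$. The local root numbers of $\pi\times\tau$ and $f_0\times\tau$ are then those of $\pi$ and $f_0$. At the other finite primes, $\pi$ and $f_0$ are unramified, and the local root numbers are $1$. So the finite contributions do not depend on $f$.

At $v_0$, moving $a_{v_0}$ across one $\lambda_i$ changes the first root number, and moving it across $b_{v_0}$ changes the second. We may place $a_{v_0}$ on either side of $b_{v_0}$ in the same gap, or in either adjacent gap. These four positions give all four pairs of signs. Choose the one with
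\[
\epsilon(\tfrac12,\pi\times\tau)=-1,\qquad
\epsilon(\tfrac12,f_0\times\tau)=\prod_{v\mid\infty}\langle s_{f_0},\Pi_v\rangle .
\]
By (A1) and (A3), there is an automorphic $\Pi_0$ with parameter $\psi_0$, whose finite components are the Langlands quotients with trivial character. Its Galois representation is
\[
r_0=\rho\oplus\rho_{f_0}\oplus\Ad f\oplus\Ad f(1).
\]

The reduction of $\Ad f$ is $\omega\oplus1\oplus\omega^{-1}$, so $[\rho\otimes\Ad f]=[\rho]$. Corollary~\ref{cor:witt} gives $\delta(\rho\otimes\Ad f)=-1$. The root number is $-1$, so the Selmer rank is even. It is at most $1$, hence zero. Therefore
\begin{equation}\label{eq:ext}
\Sel(\operatorname{Hom}(Y,\rho))=0\qquad\text{for }Y=\rho_{f_0},\ \Ad f,\ \Ad f(1).
\end{equation}

\emph{Step 2: the auxiliary level.} Choose $g\in\ker\ep$ such that $\rho(g)$, $\rho_{f_0}(g)$ and $\Ad f(g)$ have distinct eigenvalues and no eigenvalue in common. Let $(q_i)$ be an auxiliary prime with Frobenius $g$.

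Fix a sufficiently small level at a finite set $S$, at which $\Pi_0$ occurs. At $q=q_i$, take the parahoric subgroup with Levi quotient $\GL_1\times\SO_{2m-1}$, and use the kernel of its map to $\Delta_i$. Let $M_i$ be the module of forms of this level and of the weight of $\Pi_0$, localized at $\overline r_0$. It is free over $\OO[\Delta_i]$. Let $T_i$ and $\R_i$ be as in \S\ref{ss:lim}. Let $U$ be the Hecke operator at $q$ for the uniformizer of $\GL_1$. We normalize it so that its eigenvalues on $\Pi$ are eigenvalues of $r_\Pi(\phi)$, for the corresponding Frobenius lift $\phi$.

Suppose that $\Pi$ contributes to a character $\chi\ne1$ of $\Delta_i$. Then $\Pi_q$ is a subquotient of $\widetilde\chi\rtimes\Pi'$, where $\widetilde\chi$ extends $\chi$ and $\Pi'$ is spherical. The Jacquet module shows that the local $\chi$-eigenspace is a line. By (A4), the semisimplification of $r_\Pi$ at $q$ has exactly two ramified characters. Their values on $\phi$ are $U$ and $qU^{-1}$.

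The spherical representation $\Pi_{0,q}$ embeds in a representation induced from $|\cdot|^{-1/2}$ on $\GL_1$. So there is a nonzero $\Delta_i$-invariant functional $l_i$ on $M_i$ that factors through $\Pi_0$ and is an eigenvector of $U$, with eigenvalue $1$ or $q$. Let $\operatorname{ev}$ denote eigenvalues on $l_i$.

We will construct operators $t_i$ that kill every such $\Pi$, and for which $\operatorname{ev}(t_i)$ has bounded valuation for almost all $i$. This contradicts Lemma~\ref{lem:free}. The operator $t_i$ is a product of the factors described in Steps 3--6, each of bounded valuation under $\operatorname{ev}$. Let $\Pi$ contribute to some $\chi\neq1$, and suppose that no factor kills it.

\emph{Step 3: the Galois representation splits.} By Definition~\ref{def:good}(d), $\overline\rho$ has no constituent in common with the rest of $\overline r_0$. So there are compatible idempotents $e\in\R_i$ lifting the projector onto the constituents of $\overline\rho$. Put $e':=1-e$.

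Consider the finite-dimensional representation $X:=\R_\infty e'\otimes_{T_\infty,\operatorname{ev}}E$ of $\mathfrak G_\infty$. It is de Rham above $p$, its constituents are among those of $r_0$, and it is generated by $e'X$. By \eqref{eq:ext} and the choice of $g$, every subquotient of $X$ that is an extension of some $Y$ by $\rho$ splits. So $X$ has a subrepresentation $X_0$ with no constituent $\rho$, such that $X/X_0$ has only the constituent $\rho$. Then $e'X\subset X_0$, so $X=X_0$ and $eX=0$.

Hence $e\R_ie'\otimes_{\operatorname{ev}}\OO$ has bounded length. The first factor is an element of the Fitting ideal of $e\R_ie'$ of bounded valuation. It annihilates $e\R_ie'$. Thus $r_\Pi=\rho_1\oplus\rho_2$, where $\rho_1\simeq\rho_1^*(1)$ has reduction $\overline\rho$. The characteristic polynomial of $\rho_1(h)$ is that of $ehe$ on the image of $e$, and the latter has coefficients in $T_i$.

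\emph{Step 4: the first summand is $\rho$.} Let $P^e$ be this polynomial for $h=\phi$, and let $\alpha_j$ be its roots. The next factors are $P^e(U)$ and $\prod_{j\ne k}(\alpha_j-q\alpha_k)$. Their valuations are bounded by the choice of $g$. Their nonvanishing at $\Pi$ shows that $\rho_1$ has neither ramified characters nor monodromy at $q$.

So $\rho_1$ is a point of a fixed Noetherian ring, that of the admissible self-dual pseudodeformations of $\overline\rho$ on $G_{F,S}$ \cite{WWE}. By \eqref{eq:NT} and Liu's theorem, the tangent space of its generic fiber at $\rho$ is zero. Some element of the ring is therefore nonzero at $\rho$ and zero at all other points of characteristic zero. Write it as a power series in coefficients of characteristic polynomials, and substitute the corresponding coefficients for the elements $ehe$. This is the next factor. It forces $\rho_1=\rho$. By Lemma~\ref{lem:summand}, $\Pi$ has parameter $\pi\boxplus\psi'$, with $\psi'$ of dimension $8$.

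\emph{Step 5: the parameter is generic.} By the spacing of the weights, a summand of $\psi'$ with $d>1$ has the form $\tau'\boxtimes S_2$, with $\dim\tau'\le3$.

Let $P_1(x)$ be the quotient in the division of the characteristic polynomial of $\phi$ by $(x-U)(x-qU^{-1})$. The next factor is $P_1(1)$; its valuation is bounded by the choice of $g$. Suppose that $\dim\tau'$ is odd. Then $\tau'$ has no ramified character at $q$, since otherwise $r_\Pi$ would have at least four. It has a Frobenius eigenvalue $\pm1$. This eigenvalue is $1$, because $\overline\rho_2$ is a sum of powers of $\omega$. So $P_1(1)$ vanishes at $\Pi$, and this case is excluded.

Consider the two-sided ideal of $\OO[G_F]$ generated by the values of the standard polynomial identity of $2\times2$ matrices. It acts by zero on representations of dimension at most $2$. It contains an element that is invertible on $\rho\oplus\Ad f\oplus\Ad f(1)$. The next factor is the coefficient of $x^2$ in the characteristic polynomial of this element. Its value under $\operatorname{ev}$ is a nonzero constant. If $\dim\tau'=2$, the element has a kernel of dimension at least $4$ on $r_\Pi$, and the factor vanishes. So this case is excluded too.

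\emph{Step 6: the sign.} All $d_j$ are now equal to $1$. So $\Pi$ is tempered, and (A1) gives $\prod_v\langle s_\pi,\Pi_v\rangle=1$. The last factor is a fixed integral multiple of $\prod_{v\in\Sigma}h_v$, from Lemma~\ref{lem:hecke}. It forces the signs at $\Sigma$ to be $1$. At the other finite primes $\pi_v$ is unramified. There $s_\pi$ lies in the identity component of the centralizer, and the sign is again $1$. This contradicts \eqref{eq:arch}.

So $t_i$ kills every $\Pi$ with nontrivial diamond character, which completes the proof.\qed

\section{The parity theorem and its specializations}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By induction of representations we may assume $K=\Q$. By Theorem~\ref{thm:gen}, we have $[V]=[\bigoplus_j\Ind_{F_j}^\Q\rho_j]$, with each $\rho_j$ good. Corollary~\ref{cor:witt} and Theorem~\ref{thm:good} give $\delta(V)=\prod_j\delta(\rho_j)=1$.
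\end{proof}

\subsection{Abelian varieties}
\begin{corollary}
Let $A$ be an abelian variety over a number field $K$, and let $p$ be odd. Then
\[
(-1)^{\operatorname{corank}\Sel_{p^\infty}(A/K)}=w(A/K).
\]
If the $p$-primary part of the Tate--Shafarevich group of $A/K$ is finite for one odd $p$, then $(-1)^{\operatorname{rank}A(K)}=w(A/K)$.
\end{corollary}
\begin{proof}
A polarization makes $V_pA$ symplectic. It has no invariants, and $\dim H^1_f(K,V_pA)$ is the Selmer corank.
\end{proof}

The same argument applies to the twist of $V_pA$ by any orthogonal Artin representation.

\subsection{Cohomology of odd degree}
\begin{corollary}
Let $X/K$ be smooth and projective, let $p$ be odd, and put $V:=H^{2j-1}(X_{\overline K},\Q_p(j))$. Then $(-1)^{\dim H^1_f(K,V)}=w(V)$. In particular, $H^1_f(K,V)\neq0$ if $w(V)=-1$.
\end{corollary}
\begin{proof}
Poincar\'e duality and the hard Lefschetz theorem make $V$ symplectic. It is geometric, and it has no invariants by the Weil conjectures.
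\end{proof}

\subsection{Automorphic representations}
\begin{corollary}
Let $\pi$ be a regular algebraic self-dual cuspidal representation of $\GL_{2n}$ over a totally real field $F$. Let $p$ be odd, and let $V$ be the associated symplectic $p$-adic representation. Then
\[
\operatorname{ord}_{s=1/2}L(s,\pi)\equiv\dim H^1_f(F,V)\pmod2.
\]
\end{corollary}
\begin{proof}
By local--global compatibility, $w(V)$ is the sign in the functional equation of $L(s,\pi)$. By purity, $H^0(F,V)=0$.
\end{proof}

\end{document}
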